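\documentclass[10pt,oneside,a4paper,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gaussian measures under the global Birkhoff map]{Transformation of Gaussian measures under the global Birkhoff maps of the cubic NLS and KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a change of variable formula for the Gaussian measure with covariance $(1-\partial_x^2)^{-s}$ under the global Birkhoff map of the periodic defocusing cubic NLS, for every $s>0$, and under that of KdV, for every $s>-1/2$. Each of these measures is therefore equivalent to an invariant probability measure, under which the Birkhoff coordinates are independent Gaussians. The Birkhoff map of KdV preserves white noise exactly.
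\end{abstract}

\maketitle

\section{Introduction}

We consider two integrable equations on $\T:=\R/\Z$. The first is the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu=-\partial_x^2u+2|u|^2u ,
\end{equation}
with energy $H(u)=\int_\T|\partial_xu|^2+|u|^4$. The second is the Korteweg--de Vries equation (KdV)
\begin{equation}\label{KdV}
\partial_tu=-\partial_x^3u+6u\partial_xu ,
\end{equation}
for real $u$ of mean zero. We write $u=\sum u_ne^{i\xi_nx}$ with $\xi_n:=2\pi n$. The coordinates of phase space are the $u_n$ with $n\in\Lambda$, where $\Lambda=\Z$ for NLS and $\Lambda=\{1,2,\dots\}$ for KdV.

Each equation has a \emph{global Birkhoff map} $\Phi$ \cite{GK,KP}. This is a canonical change of variables after which the flow rotates every coordinate $\Phi_n(u)$ at constant speed. We normalise it to be a map of phase space into itself with $\Phi(0)=0$ and $d\Phi(0)=\mathrm{Id}$. For NLS it extends to the Fourier--Lebesgue spaces $FL^p$, $2\le p<\infty$ \cite{KM1}, and for KdV it extends to $H^{-1}$ \cite{KMT}.

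Let $\jb n:=(1+\xi_n^2)^{1/2}$ and let $g_n$ be independent complex Gaussians with density $\pi^{-1}e^{-|g|^2}$. The Gaussian measure $\g_s$ is the law of $u_n=\jb n^{-s}g_n$, $n\in\Lambda$. Formally it is proportional to $e^{-E_s(u)}du$, where
\[
E_s(u):=\sum_{n\in\Lambda}\jb n^{2s}|u_n|^2 .
\]
It lives on some $FL^p$ with $p<\infty$ exactly when $s>0$, and on $H^{-1}$ exactly when $s>-1/2$. In these ranges we fix a phase space $\X$ of full measure. For NLS we take $\X=L^2$ if $s>1/2$, and $\X=FL^p$ with $1/s<p<\infty$ if $0<s\le1/2$. For KdV we take $\X=H^{-1}$.

The question addressed here is how $\Phi$ transforms $\g_s$. Genovese, Luc\`a and Montalto \cite{GLM} proved a change of variable formula for the NLS Gibbs measure, which corresponds to $s=1$, under the first step of the normal form reduction. They present that step as a local approximation of $\Phi$, and they point out that their proof needs it to be a Hamiltonian flow, which $\Phi$ is not. For the Benjamin--Ono equation, Tzvetkov \cite[Conjecture 3.1]{Tz23} conjectured that the global Birkhoff map carries Gaussian measures to measures that are absolutely continuous with respect to Gaussians. We settle the corresponding problem for NLS and KdV in the whole of the ranges above. Let $\Pi_M$ be the projection on the modes $|n|\le M$.

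\begin{theorem}\label{T1}
Let $s>0$ for NLS, and $s>-1/2$ for KdV. The limit
\[
W_s(u):=\lim_{M\to\infty}\big(E_s(\Phi(\Pi_Mu))-E_s(\Pi_Mu)\big)
\]
exists and is finite $\g_s$-almost surely. For every Borel set $A\subset\X$,
\begin{equation}\label{main}
\g_s(\Phi(A))=\int_Ae^{-W_s(u)}\,\g_s(du).
\end{equation}
Moreover $\g_s(\Phi(\X))=1$. In particular $\Phi_*\g_s$ and $\g_s$ are equivalent.
\end{theorem}

Let $S_t$ be the continuous global flow on $\X$. For \eqref{NLS} on $L^2$ it is given by \cite{B93}, and for \eqref{KdV} by \cite{KT}. When $s\le1/2$ the mass is almost surely infinite. For NLS we then replace $|u|^2$ in \eqref{NLS} by $|u|^2-2\int_\T|u|^2$, as is customary, and $S_t$ is the flow on $FL^p$ of \cite{GH,OW}.

\begin{theorem}\label{T2}
For $s$ as in Theorem \ref{T1}, $\mu_s:=e^{-W_s}\g_s$ is a probability measure, equivalent to $\g_s$ and invariant under $S_t$. Under $\mu_s$ the Birkhoff coordinates are independent Gaussians of variance $\jb n^{-2s}$. Consequently $\g_s$ is quasi-invariant, and
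\[
\frac{d(S_t)_*\g_s}{d\g_s}=\exp\big(W_s\circ S_{-t}-W_s\big),\qquad t\in\R .
\]
\end{theorem}

In two cases the image measure is explicit.

\begin{theorem}\label{T3}
\textup{(i)} For KdV, $\Phi$ preserves the white noise $\g_0$. Thus the actions of Hill's operator with white noise potential are independent exponential random variables with means $1/(2\pi n)$.

\textup{(ii)} For NLS, let $\rho=c\,e^{-\int|u|^4}\g_1$ be the Gibbs measure. The function $\mathcal K(z):=H(\Phi^{-1}z)-\sum\xi_n^2|z_n|^2$ extends continuously from $H^1$ to $H^\sigma$ for some $\sigma<1/2$. It depends only on the $|z_n|$, and $\Phi_*\rho=c\,e^{-\mathcal K}\g_1$.
\end{theorem}

We now compare these statements with earlier work. McKean and Vaninsky \cite{MV} wrote the NLS Gibbs ensemble in action-angle variables, and Theorem \ref{T3}(ii) should be regarded as a version of their result. For large $s$ one can approach the equivalence in Theorem \ref{T1} by combining Ramer's theorem \cite{Ra} with the smoothing of $\Phi-\mathrm{Id}$ proved in \cite{KST}. That smoothing is established on $H^m$, $m\ge1$, which excludes the Gibbs measure and all rougher ones.

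The classical invariant measures are attached to the local conservation laws, and hence to integer values of $s$ \cite{LRS,B94,Zh,QV,Oh}. Theorem \ref{T2} provides one for every real $s$ in the range. The study of quasi-invariance was initiated in \cite{Tz15}. For \eqref{NLS} it has been proved for measures carried by $L^2$; see \cite{PTV,FTr,FS}. As far as we know, the range $0<s\le1/2$ had been entered only for stronger dispersion \cite{OS,FTo}. We do not treat the NLS white noise $s=0$, which lies in no $FL^p$; coordinates on it are constructed in \cite{WN}.

The proof has two parts. The first is a Liouville theorem for canonical maps (Section \ref{S6}). We join $\Phi$ to the identity by the classical scaling path $t^{-1}\Phi(t\,\cdot)$, whose generator is a time-dependent Hamiltonian vector field. In a Galerkin approximation the only error is the derivative of the \emph{energy defect} $E_s\circ\Phi-E_s$ along the high modes of this field. The role of this error is similar to that of the almost conserved energies of \cite{TV}. No smoothing property of $\Phi$ is needed.

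The second part is the estimate of the defect. It involves the actions but not the angles, so it can be read from the Floquet discriminant. We compare two expressions for the discriminant at a large spectral parameter. One is an exact identity for the quasi-momentum in terms of the gaps. The other is the perturbation determinant, used as in Killip, Vi\c san and Zhang \cite{KVZ}. Integrating over the spectral parameter to reach fractional $s$ is an idea of \cite{KoT,KVZ}.

Section \ref{S2} collects what we need about $\Phi$. The comparison just described is made in Section \ref{S3} for NLS and in Section \ref{S4} for KdV. Section \ref{S5} contains the bounds on the defect, Section \ref{S6} the change of variable formula, and Section \ref{S7} the proofs of the three theorems.

\subsection*{Notations}
We put $\|u\|_{FL^p}:=\|(u_n)\|_{\ell^p}$ and $\|u\|_{H^\sigma}^2:=E_\sigma(u)$. For KdV all spaces consist of real distributions of mean zero. Derivatives of maps are real derivatives, and $d^kF(u)$ is measured in the norm of $k$-linear maps on the space under discussion. We write $a\lesssim b$ for $a\le Cb$. An estimate holds \emph{locally in $X$} if every point of $X$ has a neighbourhood on which it holds. The constant may depend on the neighbourhood, but not on the large parameters $\kappa$, $j$, $M$.

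\section{The Birkhoff map}\label{S2}

Put $\nu=1$ for NLS and $\nu=2$ for KdV. We use the following known facts.

\smallskip\noindent(B1) For each integer $m\ge0$, $\Phi$ is a real analytic diffeomorphism of $H^m$, and it preserves the symplectic form $\sum_{n\in\Lambda}\xi_n^{1-\nu}\Im(u_n\overline{u'_n})$ \cite{GK,KP}. For KdV it extends to a real analytic diffeomorphism of $H^{-1}$ \cite{KMT}. For NLS and $2<p<\infty$ it extends to an injective real analytic map of $FL^p$ into itself, which is a local diffeomorphism at every point \cite[\S1]{KM1}.

\smallskip\noindent(B2) On smooth functions the Hamiltonian depends only on the $|\Phi_n(u)|$, and $\sum|\Phi_n(u)|^2=\sum|u_n|^2$. For NLS one also has $\sum\xi_n|\Phi_n(u)|^2=\sum\xi_n|u_n|^2$ \cite{GK,KP,KM1}.

\smallskip\noindent(B3) Let $\Delta(\lambda)$ be the trace of the monodromy matrix of
\[
f'=\begin{pmatrix}i\lambda&u\\ \bar u&-i\lambda\end{pmatrix}f\quad\text{(NLS)},\qquad -f''+uf=\lambda f\quad\text{(KdV)}.
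\]
In the first system $\lambda$ is reflected with respect to \cite{GK}, so that the $n$-th gap goes with the $n$-th mode. On the spectral gaps $G_n$, $n\in\Lambda$, put $v:=\operatorname{arccosh}(|\Delta|/2)$. The actions are
\begin{equation}\label{actions}
I_n=\frac2\pi\int_{G_n}v(t)\,dt,\qquad |\Phi_n(u)|^2=\xi_n^{\nu-1}I_n .
\end{equation}
We call $u$ \emph{finite gap} if only finitely many $I_n$ are nonzero. For such $u$ one has $\Delta=2\cos k$, where the quasi-momentum $k$ has these properties:
\begin{itemize}
\item $k^\nu$ is holomorphic off the gaps, and $k^\nu=\lambda+O(1/\lambda)$ at infinity;
\item its boundary values above and below $G_n$ are $(n\pi+iv)^\nu$ and $(n\pi-iv)^\nu$;
\item for NLS, $\Im k(\lambda)\ge\Im\lambda$ in the upper half plane;
\item for KdV, $k(\lambda)\in i(0,\infty)$ when $\lambda$ lies below the spectrum.
\end{itemize}
See \cite{MO}, \cite[\S3]{KM1} and \cite{KM2}. For KdV, $\sup v$ is bounded on bounded subsets of $H^{-1}$ \cite{Ko}.

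\smallskip
By (B1), finite gap potentials are smooth, and $\Phi^{-1}(\Pi_M\Phi(u))\to u$ in each of the above spaces. So they are dense.

\begin{lemma}\label{reg}
The map $\Phi$ is an analytic diffeomorphism of $H^\sigma$ for every real $\sigma\ge1-\nu$. For every integer $K\ge0$ we have $\|\Phi(u)\|_{H^K}\lesssim\|u\|_{H^K}$ locally in $L^2$.
\end{lemma}

\begin{proof}
The translations $\tau_y$ are the Hamiltonian flow of a quadratic form which $\Phi$ preserves, by (B2). Hence $\Phi\circ\tau_y=\tau_y\circ\Phi$. Differentiating $K$ times in $y$ expresses $\partial_x^K\Phi(u)$ as a sum of terms $d^l\Phi(u)[\partial_x^{k_1}u,\dots,\partial_x^{k_l}u]$ with $k_1+\dots+k_l=K$. Interpolation between $L^2$ and $H^K$ gives the estimate.

Let $\sigma=m+\vartheta$ with $m$ an integer and $0<\vartheta<1$. Near any point, $\Phi$ has a holomorphic extension which is Lipschitz in $H^m$ and commutes with small translations. For any small $y_0>0$,
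\[
\|u\|_{H^\sigma}^2\simeq\|u\|_{H^m}^2+\int_0^{y_0}\|\tau_yu-u\|_{H^m}^2\,y^{-1-2\vartheta}dy .
\]
So the extension is locally bounded in $H^\sigma$, and therefore holomorphic there. The same argument applies to $\Phi^{-1}$.
\end{proof}

The next identity expresses $k$ through the gaps, without reference to their position.

\begin{lemma}\label{contour}
Let $u$ be finite gap. Take $\lambda_0$ in the upper half plane \textup{(NLS)} or below the spectrum \textup{(KdV)}. If $k_0:=k(\lambda_0)$ satisfies $\Im k_0>2\sup v$, then
\[
k_0^\nu=\lambda_0+\frac1{2\pi i}\sum_{n\in\Lambda}\int_{G_n}\log\frac{(n\pi+iv(t))^\nu-k_0^\nu}{(n\pi-iv(t))^\nu-k_0^\nu}\,dt .
\]
\end{lemma}

\begin{proof}
Let $\chi:=k^\nu-k_0^\nu$. Near each gap, $\chi$ takes values in the lower half plane (NLS) or the right half plane (KdV), so $\log\chi$ is single valued there. Since $\chi=\lambda-k_0^\nu+O(1/\lambda)$, the argument principle shows that $\lambda_0$ is the only zero of $\chi$, and that it is simple. The integral of $(2\pi i)^{-1}\lambda\chi'/\chi$ over a large circle equals $k_0^\nu$. It also equals $\lambda_0$ plus the integrals around the gaps. After an integration by parts, each of these is $-(2\pi i)^{-1}\oint\log\chi\,d\lambda$. Collapsing the contours onto the gaps gives the formula.
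\end{proof}

For $0\le\theta<\nu$ we introduce the spaces
\[
X_\theta:=FL^{2/(1-\theta)}\quad\text{(NLS)},\qquad X_\theta:=H^{-\theta/2}\quad\text{(KdV)} .
\]
Thus $X_0=L^2$ and $X_\theta\subset H^{-1}$. For $\kappa\ge1$ and $\zeta>0$ we set
\[
B_\kappa(u):=\big(\tfrac{\kappa^2}4-\partial_x^2\big)^{-\nu/4}\,u\,\big(\tfrac{\kappa^2}4-\partial_x^2\big)^{-\nu/4},\qquad
Z_\zeta(u):=\sup_{M\ge1}M^{-\zeta}\|\Pi_Mu\|_{L^\infty} .
\]
Here $B_\kappa(u)$ is an operator on $L^2(\T;\mathbb C)$, in which $u$ acts by multiplication.

\begin{lemma}\label{Bbounds}
For $0\le\theta<\nu$ and $0<\zeta<\nu/2$,
\[
\|B_\kappa(u)\|_{\HS}^2\lesssim\kappa^{\theta+1-2\nu}\|u\|_{X_\theta}^2,\qquad
\|B_\kappa(u)\|_{\op}\lesssim\kappa^{\zeta-\nu}Z_\zeta(u).
\]
\end{lemma}

\begin{proof}
Summing the squares of the matrix entries, as in \cite{KVZ}, gives
\begin{align}
\|B_\kappa(u)\|_{\HS}^2&\lesssim\sum_n\varphi_\kappa(n)|u_n|^2,\qquad\varphi_\kappa(n):=\frac{\log(2+|n|/\kappa)}{\kappa+|n|}&&\text{(NLS)},\label{HS1}\\
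\|B_\kappa(u)\|_{\HS}^2&=\frac4\kappa\coth\frac\kappa4\,\sum_{n\ge1}\frac{|u_n|^2}{\kappa^2+\xi_n^2}&&\text{(KdV)}.\label{HS2}
\end{align}
The first bound follows, by H\"older's inequality in the case of NLS.

For the second, write $u=\Pi_\kappa u+\sum_N(\Pi_{2N}-\Pi_N)u$ with $N=\kappa,2\kappa,4\kappa,\dots$. The first piece contributes $O(\kappa^{\zeta-\nu}Z_\zeta)$. For the piece of index $N$, the input or the output frequency exceeds $N/2$. It therefore contributes $O((\kappa N)^{-\nu/2}N^\zeta Z_\zeta)$. These bounds sum because $\zeta<\nu/2$.
\end{proof}

The energy defect will be built from the analytic functions
\begin{equation}\label{Theta}
\Theta_\kappa(u):=\sum_{n\in\Lambda}\frac{\kappa^2}{\kappa^2+\xi_n^2}\big(|\Phi_n(u)|^2-|u_n|^2\big),\qquad u\in X_\theta .
\end{equation}

\section{The Birkhoff map for the cubic NLS}\label{S3}

Let
\[
K:=(\tfrac\kappa2+\partial_x)^{-1/2}\,u\,(\tfrac\kappa2-\partial_x)^{-1}\,\bar u\,(\tfrac\kappa2+\partial_x)^{-1/2},\qquad
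D_\kappa(u):=\kappa\Re\sum_{\ell\ge2}\frac{(-1)^{\ell-1}}\ell\tr K^\ell .
\]
Up to unitary Fourier multipliers, $K$ is the product of $B_\kappa(u)$ and its adjoint. By Lemma \ref{Bbounds}, the series converges on any given bounded subset of $X_\theta$ once $\kappa$ is large. We prove two statements in this section.

\begin{proposition}\label{PNLS}
Let $0\le\theta<1$. Locally in $X_\theta$ and for large $\kappa$, $|\Theta_\kappa-D_\kappa|\lesssim\kappa^{2\theta-2}$.
\end{proposition}

\begin{proposition}\label{range}
Let $2<p<\infty$ and $1/p<\delta<1/2$. Every $z$ with $\sup_n\jb n^\delta|z_n|<\infty$ belongs to $\Phi(FL^p)$.
\end{proposition}

We begin with the classical determinant formula. For smooth $u$ and $\Im\lambda>0$,
\begin{equation}\label{Hill1}
\Delta(\lambda)-2=(2\cos\lambda-2)\det\big(1+(-i\lambda+\partial_x)^{-1}u(-i\lambda-\partial_x)^{-1}\bar u\big).
\end{equation}
To check it, multiply the off-diagonal part $V$ of the system in (B3) by a parameter $\tau$. Both sides are entire in $\tau$ and agree at $\tau=0$. Both have logarithmic derivative $-\int_0^1\tr(\mathcal G_\tau(x,x)V(x))\,dx$, where $\mathcal G_\tau$ is the periodic Green kernel of the system.

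For $m\in\Z$ let $u^{(m)}:=e^{-i\xi_mx}u$. Conjugating the system by $\operatorname{diag}(e^{i\pi mx},e^{-i\pi mx})$ gives
\begin{equation}\label{Gal}
\Delta(\lambda;u)=(-1)^m\Delta(\lambda-m\pi;u^{(m)}),\qquad I_n(u^{(m)})=I_{n+m}(u).
\end{equation}

\begin{lemma}\label{height}
Let $u$ be smooth, $\kappa\ge20$ and $c_m:=\|B_\kappa(u^{(m)})\|_{\HS}^2$. Then $\sup v\le\kappa/20+C(1+\sup_mc_m)$, with $C$ an absolute constant.
\end{lemma}

\begin{proof}
Let $\Im\lambda=\kappa/20$, and choose $m$ with $|\Re\lambda-m\pi|\le\pi/2$. Apply \eqref{Hill1} to $u^{(m)}$ at the point $\lambda-m\pi$. The operator in the determinant, symmetrised like $K$, has trace norm $O(c_m)$. Hence $|\Delta(\lambda)|\lesssim e^{\kappa/20+Cc_m}$. The function $\Delta$ is real on $\R$ and bounded on horizontal strips. By reflection and the maximum principle, $|\Delta|\lesssim\exp(\kappa/20+C\sup_mc_m)$ on $\R$. Finally $v\le\log|\Delta|$ on the gaps.
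\end{proof}

Now let $u$ be finite gap, let $\kappa$ be large, and suppose that $\sup v\le\kappa/8$. Define $A$ by $k_0:=k(i\kappa/2)=i(\kappa/2+A)$. Since $\Im k_0\ge\kappa/2$, Lemma \ref{contour} applies and reads
\begin{equation}\label{arctan}
iA=\frac1\pi\sum_n\int_{G_n}\arctan\frac{v(t)}{n\pi-k_0}\,dt .
\end{equation}
The arguments of $\arctan$ have modulus at most $1/4$. By \eqref{actions} and H\"older's inequality,
\begin{equation}\label{Asmall}
\sum_n\frac{I_n}{|n\pi-k_0|^l}\lesssim\kappa^{\theta-l}\|\Phi(u)\|_{X_\theta}^2\quad(l=1,2,3),\qquad
|A|\lesssim\kappa^{\theta-1}\|\Phi(u)\|_{X_\theta}^2 .
\end{equation}
On the other hand, \eqref{Hill1} gives $\det(1+K)=\sinh^2(\kappa/4+A/2)/\sinh^2(\kappa/4)$. When $A$ and $\|B_\kappa(u)\|_{\HS}$ are small we may take logarithms. Computing $\tr K$ by partial fractions, we obtain
\begin{equation}\label{logdet}
\coth\frac\kappa4\,\Big(A-\sum_n\frac{|u_n|^2}{\kappa+i\xi_n}\Big)=\sum_{\ell\ge2}\frac{(-1)^{\ell-1}}\ell\tr K^\ell+O(e^{-\kappa/2}|A|^2).
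\end{equation}

\begin{proof}[Proof of Proposition \ref{PNLS}]
By density it suffices to treat finite gap $u$. The norm of $X_\theta$ is invariant under $u\mapsto u^{(m)}$. So Lemma \ref{Bbounds} and Lemma \ref{height}, with $\kappa=20$, show that $\sup v$ is locally bounded.

For large $\kappa$, insert $\arctan x=x+O(|x|^3)$ in \eqref{arctan}, and then replace $k_0$ by $i\kappa/2$. By \eqref{Asmall},
\[
A=\sum_n\frac{I_n}{\kappa+i\xi_n}+O(\kappa^{\theta-3}+|A|\kappa^{\theta-2})=\sum_n\frac{|\Phi_n(u)|^2}{\kappa+i\xi_n}+O(\kappa^{2\theta-3}).
\]
Substitute this in \eqref{logdet}, take real parts and multiply by $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{range}]
We use the shifts $u^{(m)}$ in the manner of \cite{OW}. Fix $\kappa$ large, depending only on $z$, $p$ and $\delta$. Let $u$ be a finite gap potential with $|\Phi_n(u)|\le|z_n|$ for all $n$. Put
\[
a_m:=\sum_n\frac{\kappa|u_n|^2}{\kappa^2+\xi_{n-m}^2},\qquad b_m:=\sum_n\frac{\kappa|z_n|^2}{\kappa^2+\xi_{n-m}^2},\qquad
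\varpi_m:=\Big(1+\frac{|m|}\kappa\Big)^{-\delta},
\]
and $\mathcal N(u):=\sup_ma_m/\varpi_m^2$. Since $0<2\delta<1$, we have $b_m\le C_z\kappa^{-2\delta}\varpi_m^2$. By \eqref{HS1},
\[
c_m\lesssim\sum_l\varphi_\kappa(l-m)\,a_l\lesssim\mathcal N(u)\,\varpi_m ,
\]
with constants depending only on $\delta$.

Suppose that $\mathcal N(u)\le c_*$, a small constant. Lemma \ref{height} then gives $\sup v\le\kappa/8$, and $A$ is small by \eqref{Asmall}. We have $|\Im\arctan x|\lesssim|\Im x|$ for $|x|\le1/4$, so \eqref{arctan} yields $\Re A\lesssim b_0$. From \eqref{logdet} and $|\tr K^\ell|\le c_0^\ell$ we get first $|A|\lesssim c_0$, and then $a_0\le\Re A+O(c_0^2)$. By \eqref{Gal} the same argument applies to each $u^{(m)}$. Hence $a_m\lesssim b_m+c_m^2$ for all $m$, that is,
\[
\mathcal N(u)\lesssim C_z\kappa^{-2\delta}+\mathcal N(u)^2 .
\]
If $c_*$ is small and then $\kappa$ is large, this implies $\mathcal N(u)\le c_*/2$.

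The path $t\mapsto\Phi^{-1}(t\Pi_Mz)$, $0\le t\le1$, starts at $0$ and is continuous in $H^1$. By continuity, $u^M:=\Phi^{-1}(\Pi_Mz)$ satisfies $\mathcal N(u^M)\le c_*$ for every $M$. In particular $|u^M_m|^2\le\kappa a_m\le c_*\kappa\varpi_m^2$. Since $\delta p>1$, a subsequence of $u^M$ converges in $FL^p$. Its limit is mapped to $z$.
\end{proof}

\section{The Birkhoff map for KdV}\label{S4}

We now take $K:=B_\kappa(u)$, which is self-adjoint, and
\[
D_\kappa(u):=-\frac{\kappa^3}2\sum_{\ell\ge3}\frac{(-1)^{\ell-1}}\ell\tr K^\ell .
\]
The counterpart of Proposition \ref{PNLS} is the following.

\begin{proposition}\label{PKdV}
Let $0\le\theta<2$. Locally in $X_\theta$ and for large $\kappa$, $|\Theta_\kappa-D_\kappa|\lesssim\kappa^{\theta-2}$.
\end{proposition}

\begin{proof}
Again we may assume that $u$ is finite gap. By Lemma \ref{Bbounds}, $\|K\|_{\HS}\to0$ locally uniformly as $\kappa\to\infty$. So $-\kappa^2/4$ lies below the spectrum, and $k(-\kappa^2/4)=iy$ with $y=\kappa/2+A>0$. Hill's determinant formula \cite{MW} states that
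\[
\det(1+K)=\frac{\Delta(-\kappa^2/4)-2}{2\cosh(\kappa/2)-2}=\frac{\sinh^2(\kappa/4+A/2)}{\sinh^2(\kappa/4)} .
\]
We have $\tr K=0$, because $u$ has mean zero. Hence $A=o(1)$ and $A=\log\det(1+K)+O(e^{-\kappa/2})$. Using \eqref{HS2} for $\tr K^2$, we find
\begin{equation}\label{K1}
-\frac{\kappa^3}2A=\sum_{n\ge1}\frac{\kappa^2|u_n|^2}{\kappa^2+\xi_n^2}+D_\kappa(u)+O(\kappa^3e^{-\kappa/2}).
\end{equation}

By (B3), $\sup v$ is locally bounded, so Lemma \ref{contour} applies. Its integrand is $2i$ times
\[
\arg\big((n\pi+iv)^2+y^2\big)=\frac{2n\pi v}{n^2\pi^2+y^2}\big(1+O(\kappa^{-2})\big).
\]
Together with \eqref{actions}, this gives
\[
-\kappa A-A^2=\big(1+O(\kappa^{-2})\big)\sum_{n\ge1}\frac{2|\Phi_n(u)|^2}{(\kappa+2A)^2+\xi_n^2} .
\]
The right side is $O(\kappa^{\theta-2})$, so $|A|\lesssim\kappa^{\theta-3}\le\kappa^{-1}$. Therefore $A^2\lesssim\kappa^{\theta-4}$ and $(\kappa+2A)^2=\kappa^2+O(1)$. It follows that
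\[
-\frac{\kappa^3}2A=\sum_{n\ge1}\frac{\kappa^2|\Phi_n(u)|^2}{\kappa^2+\xi_n^2}+O(\kappa^{\theta-2}).
\]
Comparison with \eqref{K1} finishes the proof.
\end{proof}

\section{Main estimates on the energy defect}\label{S5}

From now on the two equations are treated together. The range of Theorem \ref{T1} is $s>(1-\nu)/2$. We write $\g=\g_s$, $E=E_s$, and $\mathcal H:=H^m$ for a fixed integer $m\ge\max(s,1)$.

\begin{proposition}\label{defect}
There is a space $X\subset\X$, of the form $X_\theta$ or $H^\sigma$, with $\g(X)=1$ and $\mathcal H\subset X$, and there is a measurable seminorm $Z$ with values in $[0,\infty]$, such that the following holds.
\begin{enumerate}
\item[(a)] $Z(\Pi_Mu)\le Z(u)$, $Z(u)\lesssim\|u\|_{\mathcal H}$, and $\int e^{cZ^2}d\g<\infty$ for some $c>0$.
\item[(b)] There is a decomposition $\jb n^{2s}=\sum_{j\ge0}m_j(n)$, with $0\le m_j(n)\le C_j\jb n^{-2}$, and there is $\delta>0$, such that the functions
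\[
w_j(u):=\sum_{n\in\Lambda}m_j(n)\big(|\Phi_n(u)|^2-|u_n|^2\big)
\]
satisfy, locally in $X$,
\begin{equation}\label{key}
\|d^2w_j(u)\|\lesssim2^{-\delta j}\big(1+Z(u)^2\big).
\end{equation}
\end{enumerate}
When $s>1/2$ one can take $Z=0$ and $X=H^\sigma$, for any $\sigma<s-1/2$ close enough to $s-1/2$.
\end{proposition}

Note that each $w_j$ is analytic on $X$ and is $O(\|u\|_X^3)$ at the origin. Also $E\circ\Phi-E=\sum_jw_j$ on $\mathcal H$.

We pass from bounds on values to bounds on derivatives by the Landau--Kolmogorov inequality, applied on lines. If $|F|\le a$ and $\|d^kF\|\le b$ on a ball of a Banach space, with $k\ge3$, then on the concentric ball of half the radius
\begin{equation}\label{LK}
\|d^2F\|\lesssim a+a^{1-2/k}b^{2/k}.
\end{equation}

\begin{lemma}\label{second}
Let $0\le\theta<\nu$, $0<\zeta<\nu/2$ and $\eta>0$. Locally in $X_\theta$ and for large $\kappa$,
\[
\|d^2\Theta_\kappa(u)\|\lesssim\kappa^{2\theta/\nu-2+\eta}+\kappa^{\theta+2\zeta/\nu-2}Z_\zeta(u)^{2/\nu}.
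\]
\end{lemma}

\begin{proof}
Each term of $D_\kappa$ is $\kappa^{2\nu-1}$ times the trace of a product of at least $2+2/\nu$ factors. Up to unitaries, every factor is $B_\kappa(u)$ or its adjoint. Differentiate twice in a direction $h$. We put the two factors containing $h$ in the Hilbert--Schmidt norm, and the others in the operator norm. Since $\|B_\kappa(u)\|_{\op}\le1/2$ for large $\kappa$, the series sums, and Lemma \ref{Bbounds} gives
\[
|d^2D_\kappa(u)[h,h]|\lesssim\kappa^{2\nu-1}\|B_\kappa(h)\|_{\HS}^2\|B_\kappa(u)\|_{\op}^{2/\nu}\lesssim\kappa^{\theta+2\zeta/\nu-2}Z_\zeta(u)^{2/\nu}\|h\|_{X_\theta}^2 .
\]

By Propositions \ref{PNLS} and \ref{PKdV}, $F:=\Theta_\kappa-D_\kappa$ is $O(\kappa^{2\theta/\nu-2})$ on a fixed ball. For every $k$ we also have $\|d^kF\|\lesssim_k\kappa^3$ locally. This follows from \eqref{Theta} and the analyticity of $\Phi$, and from the series for $D_\kappa$. Now apply \eqref{LK} with $k$ large.
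\end{proof}

\begin{proof}[Proof of Proposition \ref{defect}]
Let $\e>0$ be small, depending on $s$, and fix an integer $J>(2|s|+1)/\e$. Consider
\[
f(y):=\frac{y^J}{\prod_{l=1}^{J+1}(y+l)}=\sum_{l=1}^{J+1}\frac{\beta_l}{y+l}.
\]
Since $-1<s<J$, we have $y^s=c\int_0^\infty\tau^sf(y/\tau)\,d\tau/\tau$ for all $y>0$, with a constant $c>0$. Take $y=\jb n^2$. Let $m_0(n)$ be the contribution of $\tau\le1$, and $m_j(n)$ that of $4^{j-1}<\tau\le4^j$. Writing $N:=2^j$, we have for $j\ge1$
\begin{equation}\label{mj}
m_j(n)\lesssim N^{2s}\min(1,\jb n/N)^{2J},\qquad
w_j=c\int_{4^{j-1}}^{4^j}\tau^s\sum_l\frac{\beta_l\tau}{1+l\tau}\,\Theta_{\sqrt{1+l\tau}}\,\frac{d\tau}\tau .
\end{equation}
Thus $w_j$ is $N^{2s}$ times a bounded superposition of functions $\Theta_\kappa$ with $\kappa\simeq N$. For bounded $j$, \eqref{key} follows from analyticity, so we assume that $j$ is large.

\smallskip\noindent\emph{The case $s\le1/2$.} Put $\theta:=1-2s+2\e$ and $\zeta:=\theta/2$. Then $0<\theta<\nu$. Take $X:=X_\theta$ and $Z:=Z_\zeta$. This $X$ is $FL^{1/(s-\e)}$ or $H^{s-1/2-\e}$, so it has full measure.

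At each point $x$, the Gaussian $\Pi_Mu(x)$ has variance $O(M^{2\zeta-\e})$. The supremum of a trigonometric polynomial of degree $M$ is controlled by its values at $O(M)$ points. A union bound gives $\g(Z>t)\lesssim e^{-ct^2}$, and (a) follows.

By Lemma \ref{second} and \eqref{mj},
\[
\|d^2w_j(u)\|\lesssim N^{2s+\theta(1+1/\nu)-2+\eta}\big(1+Z(u)^2\big).
\]
At $\e=\eta=0$ the exponent equals $(1-2s)/\nu-1$. This is negative exactly when $s>(1-\nu)/2$. Hence \eqref{key} holds for small $\e$ and $\eta$.

\smallskip\noindent\emph{The case $s>1/2$.} Put $\sigma_0:=\min(1/4,(2s-1)/4)$ and $\sigma:=s-1/2-\e\ge\sigma_0$. Take $X:=H^\sigma$ and $Z:=0$. With $\zeta:=1/2-\sigma_0$ we have $Z_\zeta(u)\lesssim\|u\|_{H^\sigma}$. Lemma \ref{second} with $\theta=0$ therefore gives, locally in $X$,
\begin{equation}\label{L2dir}
|d^2w_j(u)[h,h]|\lesssim N^{2s-1-2\sigma_0}\|h\|_{L^2}^2 .
\end{equation}

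Let $u$ range over a small ball of $X$. Split $u=y+h$ with $y:=\Pi_Lu$ and $L:=N^{1-\e}$. For large $N$, the segment from $y$ to $u$ stays in the ball of twice the radius. By \eqref{mj} and Lemma \ref{reg},
\[
|w_j(y)|+|dw_j(y)[h]|\lesssim\|m_j\Phi(y)\|_{L^2}+\|m_jy\|_{L^2}\lesssim N^{2s-J}\|y\|_{H^J}\lesssim N^{2s-\e J}\le N^{-1}.
\]
Since $\|h\|_{L^2}\lesssim L^{-\sigma}$, Taylor's formula and \eqref{L2dir} yield
\[
|w_j(u)|\lesssim N^{-1}+N^{2\e(1+\sigma)-2\sigma_0}\lesssim N^{-\sigma_0}
\]
for small $\e$. We also have $\|d^kw_j\|\lesssim_kN^{2s}$ locally, by \eqref{mj}. Now \eqref{LK} with $k$ large gives \eqref{key}, with $\delta=\sigma_0/2$.
\end{proof}

\section{Density of the transported measure}\label{S6}

Let $X$, $Z$ and $w_j$ be as in Proposition \ref{defect}. The next result uses only that proposition, (B1) and Lemma \ref{reg}. In particular it does not require $\Phi$ to be onto.

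\begin{proposition}\label{Liouville}
For every $u\in X$ with $Z(u)<\infty$, the limit $W_s(u)$ exists and equals $\sum_jw_j(u)$. Formula \eqref{main} holds for every Borel set $A\subset X$.
\end{proposition}

\begin{proof}
\emph{Step 1: the scaling path.} Set
\[
\Phi^t(u):=t^{-1}\Phi(tu)=\int_0^1d\Phi(\tau tu)u\,d\tau,\qquad w_j^t(u):=t^{-2}w_j(tu).
\]
Both are analytic in $(t,u)$, with $\Phi^0=\mathrm{Id}$ and $w_j^0=0$. Each $\Phi^t$ is an injective local diffeomorphism of $X$ and a canonical diffeomorphism of $\mathcal H$. On $\mathcal H$ we have $E\circ\Phi^t-E=w^t:=\sum_jw_j^t$.

Fix $u_0\in X$. The segment from $0$ to $u_0$ is compact. So there is a ball $B$ centred at $u_0$ such that \eqref{key} holds on $\{tu:0\le t\le1,\ u\in B\}$. We may also assume that $\Phi^t$, $\partial_t\Phi^t$, $d\Phi^t$ and $(d\Phi^t)^{-1}$ are bounded on $[0,1]\times B$. Since $d^2w_j^t(u)=d^2w_j(tu)$, integrating from the origin gives
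\begin{equation}\label{wt}
|w_j^t(u)|+\|dw_j^t(u)\|\lesssim2^{-\delta j}\big(1+Z(u)^2\big),\qquad u\in B,\ 0\le t\le1 .
\end{equation}
We have $\Pi_Mu_0\to u_0$ in $X$ and $Z(\Pi_Mu_0)\le Z(u_0)$. If $Z(u_0)<\infty$, dominated convergence in $j$ gives $w^1(\Pi_Mu_0)\to\sum_jw_j(u_0)$. This is the first assertion.

Each single $w_j^t=\sum_nm_j(n)(|\Phi^t_n|^2-|u_n|^2)$ is bounded on $[0,1]\times B$. Using \eqref{wt} only for large $j$, we get for every $\eta>0$
\begin{equation}\label{small}
|w^t(u)|\le C_\eta+\eta Z(u)^2,\qquad u\in B,\ 0\le t\le1 .
\end{equation}

\smallskip\noindent\emph{Step 2: a finite dimensional correction.} Let $z_0:=\Phi(u_0)$, and let $B'$ be the ball concentric with $B$ of half the radius. The map $(t,u)\mapsto(t,\Phi^t(u))$ is open. So there is $r>0$ such that $\Phi^t(B')$ contains the ball of radius $2r$ about $\Phi^t(u_0)$, for all $t\in[0,1]$. Choose $M_0$ such that $\|(1-\Pi_{M_0})(\Phi^t(u_0)-z_0)\|_X<r$ for these $t$, and put
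\[
h(t):=\Pi_{M_0}\big(\Phi^t(u_0)-z_0\big),\qquad\Psi^t:=\Phi^t-h(t).
\]
Then $\Psi^1=\Phi$ and $\Psi^0=\mathrm{Id}-h(0)$. Let $U$ be the ball of radius $r$ about $z_0$. Since $\Psi^t(u_0)\in U$ and $\Psi^t$ is injective, $(\Psi^t)^{-1}(U)\subset B'$ for all $t\in[0,1]$.

On $\mathcal H$ the energy defect of $\Psi^t$ is
\[
\omega^t:=E\circ\Psi^t-E=w^t-2\Re\sum_n\jb n^{2s}\,\overline{h_n(t)}\,\Phi^t_n+E(h(t)).
\]
The sum is finite. So, on $B\cap\mathcal H$, the function $\omega^t$ obeys \eqref{small} and $\|d\omega^t\|_{X^*}\lesssim1+Z^2$.

Define $Y^t:=(d\Psi^t)^{-1}\partial_t\Psi^t$. This vector field is continuous from $X$ to $X$, bounded on $[0,1]\times B$, and smooth from $\mathcal H$ to $\mathcal H$. It is the derivative at $\tau=0$ of the canonical maps $(\Psi^t)^{-1}\circ\Psi^{t+\tau}$, so it is locally Hamiltonian. The symplectic form is diagonal in $n$. Hence the $2\times2$ block of $dY^t$ in each coordinate plane has zero trace. In particular $\Pi_MY^t$ is divergence free on the finite dimensional space $\Pi_MX$.

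\smallskip\noindent\emph{Step 3: Galerkin approximation.} Let $g\in C^1(X)$ be supported in $U$, bounded, and with bounded derivative. Put $G^t:=g\circ\Psi^t$, which vanishes outside $B'$. Consider
\[
\mathcal J_M(t):=\int G^t(\Pi_Mu)\,e^{-\omega^t(\Pi_Mu)}\g(du)=C_M\int_{\Pi_MX}F^t(u)\,du,\qquad F^t:=(g\,e^{-E})\circ\Psi^t ,
\]
where $C_M$ is the Gaussian normalisation. The chain rule on $\mathcal H$ gives $\partial_tF^t=dF^t[Y^t]$. The term $dF^t[\Pi_MY^t]$ integrates to zero, by Step 2.

It remains to consider $R^t:=(1-\Pi_M)Y^t$. We have $F^t=G^te^{-\omega^t-E}$, and $dE(u)[R^t(u)]=0$ for $u\in\Pi_MX$. Therefore
\[
\mathcal J_M'(t)=\int\Big(\big(dG^t[R^t]-G^t\,d\omega^t[R^t]\big)e^{-\omega^t}\Big)(\Pi_Mu)\,\g(du).
\]
Since $Z(\Pi_Mu)\le Z(u)$, it follows that
\[
|\mathcal J_M(1)-\mathcal J_M(0)|\lesssim\int_0^1\!\!\int\mathbf 1_B(\Pi_Mu)\big(1+Z(u)^2\big)e^{\eta Z(u)^2}\big\|(1-\Pi_M)Y^t(\Pi_Mu)\big\|_X\,\g(du)\,dt .
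\]
The last factor is bounded where $\Pi_Mu\in B$. It tends to zero for every $u\in X$, because $Y^t(\Pi_Mu)\to Y^t(u)$ in $X$. Take $\eta$ smaller than the constant in Proposition \ref{defect}(a). By dominated convergence, the right side tends to zero.

For $M\ge M_0$, a translation in $\Pi_MX$ gives $\mathcal J_M(0)=\int g(\Pi_Mu)\,d\g$, which tends to $\int g\,d\g$. By Step 1 and \eqref{small}, $\mathcal J_M(1)$ tends to $\int(g\circ\Phi)\,e^{-W_s}d\g$. Hence
\[
\int g\,d\g=\int(g\circ\Phi)\,e^{-W_s}\,d\g .
\]

A power of the norm of $X$ is $C^1$, so such functions $g$ determine finite Borel measures on $U$. Thus $\g$ and $\Phi_*(e^{-W_s}\g)$ agree on $U$. Countably many such balls cover the open set $\Phi(X)$. As $\Phi$ is a homeomorphism onto this set, \eqref{main} follows.
\end{proof}

\section{Quasi-invariance and invariant measures}\label{S7}

\begin{proof}[Proof of Theorem \ref{T1}]
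We first check that $\g(\Phi(X))=1$. If $X$ is a Sobolev space, then $\Phi(X)=X$ by Lemma \ref{reg}. Otherwise $X=FL^p$ with $1/p<s\le1/2$. Choose $\delta\in(1/p,s)$. Almost surely $\sup_n\jb n^\delta|z_n|<\infty$, so the claim follows from Proposition \ref{range}.

Now let $A\subset\X$ be a Borel set. The set $A\setminus X$ is null. Its image is disjoint from $\Phi(X)$, by injectivity, so it is null as well. Proposition \ref{Liouville}, applied to $A\cap X$, gives \eqref{main}. Since $W_s$ is finite almost surely and $\Phi(\X)$ has full measure, $\Phi_*\g$ and $\g$ have the same null sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1} says that $\mu_s$ is a probability measure equivalent to $\g$, and that $\Phi_*\mu_s=\g$. This gives the law of the Birkhoff coordinates.

By (B2), smooth solutions satisfy $\Phi_n(S_tu)=e^{it\Omega_n(\Phi(u))}\Phi_n(u)$, where the real frequency $\Omega_n(z)$ depends only on the moduli $|z_l|$. This includes the renormalised NLS, whose Hamiltonian is $H-2(\int|u|^2)^2$.

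Let $u\in\X$, and suppose that all the coordinates of $z=\Phi(u)$ are nonzero. Approximate $u$ by $\Phi^{-1}(\Pi_Mz)$. By continuity of $S_t$ and $\Phi$,
\[
\Phi_n(S_tu)=z_n\lim_{M\to\infty}e^{it\Omega_n(\Pi_Mz)} .
\]
The limit is a Borel function of the moduli alone, and it has modulus one. Under $\g$ the arguments of the $z_n$ are independent, uniform, and independent of the moduli. So this rotation preserves $\g$. Hence $\Phi_*(S_t)_*\mu_s=\g=\Phi_*\mu_s$, and injectivity of $\Phi$ gives $(S_t)_*\mu_s=\mu_s$. The formula for the density follows from $\g=e^{W_s}\mu_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For KdV, (B2) gives $E_0\circ\Phi=E_0$ on smooth functions, so $W_0=0$. Thus $\Phi_*\g_0=\g_0$. By \eqref{actions}, the sequence $(I_n)$ has the law of $(|g_n|^2/\xi_n)$. This proves (i).

For NLS with $s=1$, (B2) and the definition of $\mathcal K$ give, on $H^1$,
\[
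\mathcal K(\Phi(u))=\int_\T|u|^4\,dx-W_1(u).
\]
In Proposition \ref{defect} we may take $Z=0$ and $X=H^\sigma$ with $1/4\le\sigma<1/2$. By \eqref{wt} and the Sobolev embedding, the right side is continuous on $H^\sigma$. By Lemma \ref{reg}, it defines a continuous extension of $\mathcal K$ to $H^\sigma$. By density, the extension still depends only on the moduli. Finally $\rho=c\,e^{-\mathcal K\circ\Phi}\mu_1$, and so $\Phi_*\rho=c\,e^{-\mathcal K}\g_1$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{B93} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).
\bibitem{B94} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, Comm. Math. Phys. 166 (1994).
\bibitem{FS} J. Forlano, K. Seong, Transport of Gaussian measures under the flow of one-dimensional fractional nonlinear Schr\"odinger equations, Comm. Partial Differential Equations 47 (2022).
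\bibitem{FTo} J. Forlano, L. Tolomeo, Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations, arXiv:2205.11453.
\bibitem{FTr} J. Forlano, W. Trenberth, On the transport of Gaussian measures under the one-dimensional fractional nonlinear Schr\"odinger equations, arXiv:1812.06877.
\bibitem{GLM} G. Genovese, R. Luc\`a, R. Montalto, Transformation of the Gibbs measure of the cubic NLS and fractional NLS under an approximated Birkhoff map, arXiv:2312.09795.
\bibitem{GK} B. Gr\'ebert, T. Kappeler, \emph{The defocusing NLS equation and its normal form}, EMS, 2014.
\bibitem{GH} A. Gr\"unrock, S. Herr, Low regularity local well-posedness of the derivative nonlinear Schr\"odinger equation with periodic initial data, SIAM J. Math. Anal. 39 (2008).
\bibitem{KMT} T. Kappeler, C. M\"ohr, P. Topalov, Birkhoff coordinates for KdV on phase spaces of distributions, Selecta Math. 11 (2005).
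\bibitem{KM1} T. Kappeler, J.-C. Molnar, On the wellposedness of the defocusing mKdV equation below $L^2$, SIAM J. Math. Anal. 49 (2017); arXiv:1606.07052.
\bibitem{KM2} T. Kappeler, J.-C. Molnar, On the wellposedness of the KdV/KdV2 equations and their frequency maps, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{KP} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{KST} T. Kappeler, B. Schaad, P. Topalov, Semi-linearity of the non-linear Fourier transform of the defocusing NLS equation, arXiv:1505.04455.
\bibitem{KT} T. Kappeler, P. Topalov, Global wellposedness of KdV in $H^{-1}(\T,\R)$, Duke Math. J. 135 (2006).
\bibitem{KVZ} R. Killip, M. Vi\c san, X. Zhang, Low regularity conservation laws for integrable PDE, Geom. Funct. Anal. 28 (2018).
\bibitem{KoT} H. Koch, D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, Duke Math. J. 167 (2018).
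\bibitem{Ko} E. Korotyaev, Characterization of the spectrum of Schr\"odinger operators with periodic distributions, Int. Math. Res. Not. (2003).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, Statistical mechanics of the nonlinear Schr\"odinger equation, J. Stat. Phys. 50 (1988).
\bibitem{MW} W. Magnus, S. Winkler, \emph{Hill's equation}, Interscience, 1966.
\bibitem{MO} V. A. Marchenko, I. V. Ostrovskii, A characterization of the spectrum of Hill's operator, Mat. Sb. 97 (1975).
\bibitem{MV} H. P. McKean, K. L. Vaninsky, Cubic Schr\"odinger: the petit canonical ensemble in action-angle variables, Comm. Pure Appl. Math. 50 (1997).
\bibitem{Oh} T. Oh, Invariance of the white noise for KdV, Comm. Math. Phys. 292 (2009).
\bibitem{OS} T. Oh, K. Seong, Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation in negative Sobolev spaces, J. Funct. Anal. 281 (2021).
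\bibitem{OW} T. Oh, Y. Wang, Global well-posedness of the one-dimensional cubic nonlinear Schr\"odinger equation in almost critical spaces, J. Differential Equations 269 (2020).
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, Transport of Gaussian measures by the flow of the nonlinear Schr\"odinger equation, Math. Ann. 378 (2020).
\bibitem{QV} J. Quastel, B. Valk\'o, KdV preserves white noise, Comm. Math. Phys. 277 (2008).
\bibitem{Ra} R. Ramer, On nonlinear transformations of Gaussian measures, J. Funct. Anal. 15 (1974).
\bibitem{Tz15} N. Tzvetkov, Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations, Forum Math. Sigma 3 (2015).
\bibitem{Tz23} N. Tzvetkov, New non degenerate invariant measures for the Benjamin--Ono equation, arXiv:2304.10165.
\bibitem{TV} N. Tzvetkov, N. Visciglia, Invariant measures and long-time behavior for the Benjamin--Ono equation, Int. Math. Res. Not. (2014).
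\bibitem{Zh} P. Zhidkov, \emph{Korteweg--de Vries and nonlinear Schr\"odinger equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.
\bibitem{WN} Cubic NLS on the circle with white-noise initial data: a strong solution, preprint, arXiv:2612.12903.
\end{thebibliography}

\end{document}
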